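# Sine-kernel statistics for the randomized Hadamard transform and for random quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unitary matrices made of random phases and a fixed scattering matrix have long been expected to have the local eigenvalue statistics of a Haar unitary matrix. We prove this when the rows of the scattering matrix are put in a typical order. Let $W$ be any unitary matrix whose entries are bounded away from one in modulus, and let $D$ be a diagonal matrix of independent uniform phases. For almost every permutation matrix $R$, the rescaled eigenvalues of $RWD$ converge to the sine process. The result covers the complex Subsampled Randomized Hadamard Transform (SRHT) with all rows retained, and quantum graphs on random directed regular graphs of every fixed degree $d\ge2$. Our starting point is the norm-equalization argument that Boutsidis and Gittens used to analyze the SRHT. We transfer it from fixed inputs to the eigenvectors of the transform itself.

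**Key words.** Hadamard transform, quantum graphs, bulk universality, sine process.

**AMS subject classifications.** 60B20, 15B52, 81Q50

## 1. Introduction

A Haar-distributed $n\times n$ unitary matrix depends on $n^2$ random parameters. Its eigenvalues, rescaled to unit mean spacing, converge to the sine process. Many unitary matrices that arise in practice carry far less randomness. In numerical linear algebra, a Haar matrix is often replaced by the SRHT [1, 8, 21]. In wave mechanics, propagation on a network with $n$ bonds is described by $n$ phases and a fixed sparse unitary matrix.

Kottos and Smilansky [15] observed that such networks, called quantum graphs, show the statistics that Bohigas, Giannoni and Schmit [7] conjectured for chaotic systems. Tanner [20] made this a conjecture about ensembles $DS$ with $S$ fixed. To our knowledge, it has not been proved for any family of graphs of bounded degree.

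**Definition 1.1 (Randomized transform).** Given a unitary $W\in\mathbb C^{n\times n}$, let $\Theta=RWD$, where

- $D$ is diagonal, with independent entries uniform on the unit circle;
- $R$ is a permutation matrix, uniformly random and independent of $D$ unless stated otherwise.

When $W$ is the normalized Walsh–Hadamard matrix, $\Theta$ is the SRHT with all $n$ rows sampled and with phases in place of signs.

**Definition 1.2 (Sine process).** The sine process is the point process on $\mathbb R$ whose $k$-point correlation functions are
$$\varrho_k(x_1,\dots,x_k)=\det\left[\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\right]_{i,j\le k}.$$

This article shows that the eigenvalues of $\Theta$ converge locally to the sine process (Theorem 2.1), and deduces the conjecture for almost every directed regular graph (Theorem 3.1).

Boutsidis and Gittens [8], extending Tropp [21], show that a random diagonal followed by a fixed transform equalizes the column norms of any *fixed* matrix. They treat the diagonal by Lipschitz concentration and then treat $R$ as sampling without replacement. We follow the same two steps in Lemma 4.3. The obstacle is that eigenvectors are not fixed, since they depend on $R$ and $D$. Lemma 4.4 removes it: a stable property that holds with high enough probability for every fixed input also holds for the eigenvectors.

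### 1.1. Beyond the SRHT

We use no algebraic property of the Hadamard matrix. The matrix $W$ may be a Fourier or cosine transform, or a direct sum of $2\times2$ rotations through a fixed angle in $(0,\pi/2)$.

### 1.2. Roadmap

Section 2 states the main theorem and compares it with earlier work. Section 3 applies it to quantum graphs. Section 4 studies eigenvalue counts and eigenvectors, and Section 5 proves the two theorems.

### 1.3. Preliminaries

We write $\|\cdot\|$ for the Euclidean or Frobenius norm and $\|\cdot\|_{\rm op}$ for the spectral norm. Put
$$P=DR,\qquad U=PW=D\Theta D^{-1}.$$
Thus $P$ is Haar distributed on the group of unitary monomial matrices, and $U$ has the same spectrum as $\Theta$.

The eigenvalues of $U$ are $e^{i\theta_a}$ with $\theta_a\in(-\pi,\pi]$, and $u_a$ are orthonormal eigenvectors. We set $w_a(x)=|u_a(x)|^2$ and $p_a=n\theta_a/2\pi$. For an arc $I$, let $N_I$ count the eigenvalues in $I$, and let $\mu_x(I)=\sum_{\theta_a\in I}w_a(x)$.

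The dimension $n$ is always large, and we fix the scales
$$M=n^{1/500},\qquad \alpha=M^{-25}=n^{-1/20},\qquad \varepsilon=\alpha^3 .$$
Constants $C,c>0$ may depend on the parameter $\kappa$ below and, in Section 5, on the test functions.

We use two standard concentration inequalities [17].

- An $\ell$-Lipschitz function of independent uniform angles deviates from its mean by more than $\tau$ with probability at most $2e^{-\tau^2/(4\pi\ell^2)}$.
- If a function of a uniform permutation of at most $n$ objects changes by at most $\ell$ under each transposition, the corresponding probability is at most $2e^{-\tau^2/(2n\ell^2)}$.

## 2. Eigenvalue statistics of randomized transforms

**Theorem 2.1.** *Fix $\kappa<1$. For each $n$ in an infinite set of integers, let $W_n$ be an $n\times n$ unitary matrix with $\max_{x,y}|(W_n)_{xy}|\le\kappa$. There are sets $\mathcal R_n$, containing at least a fraction $1-n^{-1/2500}$ of all permutation matrices for large $n$, with the following property.*

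*For every choice of $R_n\in\mathcal R_n$, the point process $\Xi_n=\sum_a\delta_{p_a}$ of $R_nW_nD$ converges in distribution to the sine process. Moreover, for every $k$ and every $f\in C_c(\mathbb R^k)$,*
$$\mathbb E\sum_{a_1,\dots,a_k\ \mathrm{distinct}}f(p_{a_1},\dots,p_{a_k})\longrightarrow\int f\varrho_k. \tag{2.1}$$
*The same conclusions hold when $R_n$ is uniformly random.*

The proof is in Section 5.2. Some condition on $W$ is needed: for $W=I$, the spectrum is a union of arithmetic progressions, one for each cycle of $R$. The permutation matters too. For symmetric $W$, the matrix $WD$ is similar to a symmetric unitary matrix, and one expects the statistics of the orthogonal class.

We do not treat real signs, and we obtain no rate of convergence.### 2.1. Detailed comparison to prior work

#### 2.1.1. Randomized Hadamard transforms

Tropp [21] and Boutsidis and Gittens [8] bound the singular values of an SRHT applied to a fixed matrix. Yang [22] obtains the optimal embedding dimension after a second randomization. Anderson and Farrell [2] prove asymptotic freeness for Hadamard matrices randomized by signs and permutations. These results concern extreme singular values or global distributions. They do not resolve the scale of one eigenvalue spacing.

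#### 2.1.2. Unitary designs

A $t$-design imitates Haar measure on polynomials of degree $t$. Gulati, Khurana and Tomer [13] show that five phase layers separated by Hadamard transforms are pseudorandom. Huang, Ramkumar and Wright [14] obtain an approximate $n/8$-design from $O(\log n)$ phase layers separated by fixed Haar-typical matrices. The spectral gap of Baer and Haah [4] gives designs of every order, at a depth at least proportional to $t$.

The sine process involves $\operatorname{tr}U^m$ for $m$ an arbitrarily large multiple of $n$, so the design route needs $t\gg n$. Theorem 2.1 uses a single layer, and it holds for sparse $W$, where $U$ is far from being a design.

#### 2.1.3. Random regular graphs

Bauerschmidt, Huang, Knowles and Yau [5] prove bulk universality for adjacency matrices of random regular graphs of polynomially growing degree. Lemma 4.2 uses a simple form of their switching idea.

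Backhausz and Szegedy [3] show by counting that approximate eigenvectors of random regular graphs of fixed degree are Gaussian. This is the closest precedent for Lemma 4.4. We replace their entropy inequalities with a Gaussian integral that has polynomially small errors.

#### 2.1.4. Other ingredients

Lemma 4.1 is a unitary form of Minami's estimate [18], proved as in [9]. Lemma 4.7 uses the Fourier metric of [11]. Identifying a local limit through integration by parts (loop equations) or through conditional laws is an established strategy; see [10] for the latter. Our last step is a theorem of Kuijlaars and Miña-Díaz [16].

## 3. Quantum graphs

Fix $d\ge2$ and take $m$ vertices, each with $d$ input ports, $d$ output ports and a unitary scattering matrix $\sigma_v\in\mathbb C^{d\times d}$. A *wiring* joins the $n=dm$ outputs bijectively to the inputs by directed bonds. A uniform wiring is the configuration model of a directed $d$-regular graph.

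If the wiring has permutation matrix $R$ and the bonds have lengths $\ell_1,\dots,\ell_n$, the evolution operator at wave number $s$ is
$$U(s)=\operatorname{diag}(e^{is\ell_x})\,R\,\bigoplus_v\sigma_v .$$
Let $p_a(s)$ denote its rescaled eigenphases.

**Theorem 3.1.** *Suppose that all entries of the $\sigma_v$ have modulus at most $\kappa<1$. For large $n$, all but a fraction $n^{-1/2500}$ of the wirings can be retained so that the following holds. Along every sequence of retained wirings, with any rationally independent lengths, and for every $f\in C_c(\mathbb R^k)$,*
$$\lim_{n\to\infty}\lim_{T\to\infty}\frac1T\int_0^T\sum_{a_1,\dots,a_k\ \mathrm{distinct}}f\big(p_{a_1}(s),\dots,p_{a_k}(s)\big)\,ds=\int f\varrho_k .$$

The graph is fixed in the inner limit, and the only average is over the wave number.

### 3.1. Periodic orbits and field theory

Earlier support for this behavior comes from periodic-orbit expansions [6] and supersymmetric calculations [12, 19]. Both involve approximations that are not controlled.

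Tanner's conjecture [20] is broader than Theorem 3.1. It concerns every sequence of graphs whose classical Markov chain has a large enough spectral gap. We prove the prediction for almost every wiring. We do not treat undirected graphs with time-reversal symmetry.

## 4. Matrix computations with randomized transforms

Throughout, $|W_{xy}|\le\kappa$, and we may assume $\kappa\ge1/2$.

### 4.1. Counting eigenvalues

For $|z|<1$, let $G=(I-zU)^{-1}$. Let the columns of $E$ be one or two standard basis vectors, and put
$$Q=I-EE^*,\qquad S=zE^*U(I-zQU)^{-1}E.$$
Then
$$E^*GE=(I-S)^{-1},\qquad \|S\|_{\rm op}\le|z|. \tag{4.1}$$
To see this, take $\psi=(I-zQU)^{-1}E\xi$. We have $E^*\psi=\xi$ and $(I-zU)\psi=E(I-S)\xi$, which gives the identity. Also $zU\psi=Q\psi+ES\xi$. Hence $|z|^2(\|\xi\|^2+\|Q\psi\|^2)=\|Q\psi\|^2+\|S\xi\|^2$, which gives the bound.

**Lemma 4.1 (Counts are at most Poissonian).** *Fix $R$. For an arc $I$, put $\lambda=n|I|/2\pi$. Then $\mathbb EN_I=\lambda$ and*
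$$\mathbb E\,N_I(N_I-1)\cdots(N_I-k+1)\le\lambda^k\qquad(k\ge1).$$
*In particular, $\operatorname{Var}N_I\le\lambda$, and the spectrum is almost surely simple.*

*Proof.* Take $E=e_x$ in (4.1). Then $S$ is $D_{xx}$ times a quantity that does not depend on $D_{xx}$. So the average of $G_{xx}(z)=\int(1-ze^{i\theta})^{-1}d\mu_x(\theta)$ over $D_{xx}$ is $1$ for every $z$. The average of $\mu_x$ over $D_{xx}$ is therefore normalized arc length. Since $N_I=\sum_x\mu_x(I)$, this gives the mean.

Let $U'$ be $U$ with $D_{xx}$ resampled, and let $N_I'$ be its count. We may take $I$ closed, with center $\theta_0$. Then $N_I$ is the largest dimension of a subspace on which
$$\operatorname{Re}\langle v,e^{-i\theta_0}Uv\rangle\ge\cos(|I|/2)\|v\|^2.$$
The matrices $U$ and $U'$ agree on a hyperplane, so $N_I'\ge N_I-1$. In falling-factorial notation,
$$(N_I)_k=\sum_x\mu_x(I)(N_I-1)_{k-1},\qquad \mu_x(I)(N_I-1)_{k-1}\le\mu_x(I)(N'_I)_{k-1}.$$
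The count $N_I'$ is independent of $D_{xx}$ and has the law of $N_I$. Hence $\mathbb E(N_I)_k\le\lambda\,\mathbb E(N_I)_{k-1}$. Simplicity follows from the case $k=2$, by covering the circle with short arcs. ∎

In the rest of this section, $R$ is random.

**Lemma 4.2 (Local spectral measures).** *If $|I|\le\varepsilon$, then $\mathbb E\mu_x(I)^2\le C\varepsilon^2$ for every $x$.*

*Proof.* Let $|z|=1-\varepsilon$ and $E=[e_x,e_y]$ with $y\ne x$. By (4.1),
$$|S_{21}|=|G_{yx}|\,|\det(I-S)|\le4|G_{yx}|,$$
and likewise $|S_{12}|\le4|G_{xy}|$.

Exchanging rows $x$ and $y$ of $U$ preserves its law, leaves $QU$ unchanged, and exchanges the rows of $S$. The diagonal entries of $S$ therefore have the same laws as the off-diagonal entries, and
$$\mathbb E\|S\|^2\le32\,\mathbb E(|G_{xy}|^2+|G_{yx}|^2).$$
By (4.1), $|G_{xx}-1|\le\|S\|/\varepsilon$. Average over $y$ and use $\|G\|_{\rm op}\le1/\varepsilon$ to obtain
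$$\mathbb E|G_{xx}-1|^2\le\frac{64}{(n-1)\varepsilon^4}\le C.$$
Finally, $\operatorname{Re}(2G_{xx}-1)$ is the Poisson integral of $\mu_x$. It is at least $c\mu_x(I)/\varepsilon$ when $-\arg z$ is the center of $I$. ∎

### 4.2. Randomized transforms applied to fixed vectors

For $z\in\mathbb C$, let $J(z)=\mathbb E\,e^{i\operatorname{Re}(\omega z)}$ with $\omega$ uniform on the unit circle. This is the Bessel function $J_0(|z|)$. It is real, bounded by $1$ and $1$-Lipschitz, and it satisfies
$$|J(z)-J(z')|\le\tfrac14\big||z|^2-|z'|^2\big|,\qquad J(z)=1-\tfrac14|z|^2+O(|z|^4).$$
For independent uniform phases $\omega_y$,
$$\mathbb E\,J\Big(b+\sum_y\omega_yz_y\Big)=J(b)\prod_yJ(z_y). \tag{4.2}$$
Call $r\ge0$ *Rayleigh* if $r^2/4$ is a standard exponential variable. Then $\mathbb Er^2=4$ and $\mathbb Er^4=32$, and for $u\ge0$,
$$\mathbb E_rJ(r\sqrt u)=e^{-u},\qquad \mathbb E_r\big(1-\tfrac{r^2}4\big)J(r\sqrt u)=ue^{-u}. \tag{4.3}$$

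For $v\in\mathbb C^n$, define
$$\Phi(v)=\frac1n\sum_xJ(\sqrt n\,v_x),\qquad \mathcal T(v)=\frac1n\sum_x\prod_y\Phi(|W_{xy}|v),$$
$$F(v)=\frac1n\sum_x\big(1-e^{-n|v_x|^2}\big)=1-\mathbb E_r\Phi(rv).$$
Let $\Delta(v)$ be the distance from $v$ to the set $\{v':n\|v'\|_\infty^2\le M^5/4\}$.

All four functions are invariant under unitary monomial matrices. The functions $\Phi$, $F$ and $\Delta$ are $2$-Lipschitz. Both $\Phi$ and $\mathcal T$ change by at most
$$\tfrac14(\|v\|+\|v'\|)\|v-v'\| \tag{4.4}$$
between $v$ and $v'$.

Call $v$ *$\delta$-typical* if
$$|\Phi(Wv)-\mathcal T(v)|\le2\|v\|\Delta(v)+\delta \tag{4.5}$$
and
$$F(Wv)\ge\kappa^{-2}F(\kappa v)-2\|v\|^4-\delta. \tag{4.6}$$
The first condition says that, for flat $v$, the entries of $Wv$ look like weighted sums of independent entries of $v$. The second says that $W$ spreads out large entries.

**Lemma 4.3 (Equalization of a fixed vector).** *If $\|v\|\le2\log n$, then $Pv$ is $M^{-9/2}$-typical with probability at least $1-8\exp(-cn^{0.96})$.*

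*Proof.* Write $v=v^\sharp+v^\flat$, where $v^\sharp$ contains the entries with $n|v_x|^2>M^5$. There are $s\le n\|v\|^2/M^5$ such entries, and $\|v^\sharp\|\le2\Delta(v)$.

Condition on the positions and phases that $P$ gives these entries. Then $b=WPv^\sharp$ is fixed. Let $r$ be either the constant $1$ or Rayleigh, and put $X=\mathbb E_r\Phi(rWPv)$.

*The phases.* Given the permutation, $X$ is a $2\sqrt{M^5/n}$-Lipschitz function of the remaining angles. By (4.2), its mean is
$$X'(z)=\mathbb E_r\,\frac1n\sum_xJ(r\sqrt n\,b_x)\prod_yJ(r|W_{xy}|z_y),\qquad z_y=\sqrt n\,|(Pv^\flat)_y|.$$
Hence $|X-X'|\le M^{-5}$, except with probability $2\exp(-cn/M^{15})$.

*The sampling.* The columns of $W$ are unit vectors and $\mathbb Er^2\le4$, so
$$|X'(z)-X'(\tilde z)|\le\frac1n\sum_y|z_y^2-\tilde z_y^2|. \tag{4.7}$$
A transposition changes $X'$ by at most $2M^5/n$. Therefore $|X'-\mathbb EX'|\le M^{-5}$, except with probability $2\exp(-cn/M^{20})$. Note that $n/M^{20}=n^{0.96}$.

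*The mean.* Let $\tilde z$ consist of independent samples from the $n$ values $\sqrt n|v^\flat_x|$. We couple $\tilde z$ with $z$ in two steps.

First, give the $j$th smallest of the $n$ values to the position of the $j$th smallest sample, breaking ties at random. This produces a uniform arrangement. The right side of (4.7) is then the integral over $[0,M^5]$ of the absolute difference between an empirical distribution function and the true one. Its mean is at most $M^5/\sqrt n$.

Second, swap the $s$ zeros that came from $v^\sharp$ into the conditioned positions. This produces the law of $z$, at a mean cost of at most $2s\|v\|^2/n$ in (4.7).

Combining the three parts, with the stated probability and for both choices of $r$,
$$\left|X-\mathbb E_r\,\frac1n\sum_xJ(r\sqrt n\,b_x)\prod_y\Phi(r|W_{xy}|v^\flat)\right|\le\frac{C\log^4n}{M^5}. \tag{4.8}$$

Take $r=1$. Replacing each $J(\sqrt n\,b_x)$ by $1$ costs at most $\|v^\sharp\|^2/4$. Replacing $v^\flat$ by $v$ costs at most $\|v\|\|v^\sharp\|/2$, by (4.4). This proves (4.5) for $Pv$.

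Now take $r$ Rayleigh. If $0\le a_y\le2$, $\sum_ya_y\le A$ and $|j|\le1$, then
$$1-j\prod_y(1-a_y)\ge\sum_ya_y-A^2.$$
For $A>1$ the right side is negative. For $A\le1$, use $0\le\prod(1-a_y)\le1-\sum a_y+A^2/2$.

Apply this in (4.8) with $a_y=1-\Phi(r|W_{xy}|v^\flat)$ and $A=r^2\|v\|^2/4$. We obtain
$$F(WPv)\ge\frac1n\sum_{x,y}F(|W_{xy}|v^\flat)-2\|v\|^4-\frac{C\log^4n}{M^5}.$$
The function $t\mapsto F(tv^\flat)/t^2$ is nonincreasing. So the first term is at least
$$\kappa^{-2}F(\kappa v^\flat)\ge\kappa^{-2}F(\kappa v)-4s/n.$$
This proves (4.6) for $Pv$. ∎

### 4.3. From fixed vectors to eigenvectors

Call $Y\in\mathbb C^{n\times2}$ an *approximate eigenframe* if $\|Y\|^2\le2$ and $\|UY-Y\Lambda\|\le\varepsilon$ for some diagonal unitary $2\times2$ matrix $\Lambda$.

**Lemma 4.4 (Transfer).** *Let $\mathcal A\subset\{Y:\|Y\|^2\le2\}$ be a Borel set, and let $\mathcal A^+$ be its closed $2\alpha$-neighborhood. Suppose that*
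$$\mathbb P\,[PZ\in\mathcal A^+]\le e^{-20\alpha n}\qquad\text{for every }Z\in\mathbb C^{n\times2}.$$
*Then, with probability at least $1-e^{-\sqrt n}$, no approximate eigenframe lies in $\mathcal A$.*

*Proof.* Let $\sigma^2=\alpha^4/n$ and $g(Z)=(\pi\sigma^2)^{-2n}e^{-\|Z\|^2/\sigma^2}$. For $\Lambda=\operatorname{diag}(\lambda_1,\lambda_2)$, define
$$\mathcal I_\Lambda=\int_{\mathcal A^+}g(UY-Y\Lambda)\,dY.$$
We show that $\mathcal I_\Lambda$ has a small mean, and that an approximate eigenframe in $\mathcal A$ forces it to be much larger.

For $0<\rho<1$, put $\eta^2=(1-\rho)^2/\rho$. If $|\mu|=|\lambda|=1$, then $|\mu-\lambda|^2+\eta^2=|\mu-\rho\lambda|^2/\rho$. Diagonalizing any unitary $V$ therefore gives
$$\int g(VZ-Z\Lambda)e^{-\eta^2\|Z\|^2/\sigma^2}dZ=\rho^{2n}\prod_{j=1}^2|\det(V-\rho\lambda_j)|^{-2}. \tag{4.9}$$

*Determinants.* Let $\mathcal Z=\sum_{j=0}^n|\operatorname{tr}\wedge^jU|$, which bounds $|\det(U-z)|$ for $|z|\le1$. Distinct products of phases are orthogonal, so
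$$\mathbb E|\operatorname{tr}\wedge^jU|^2=\sum_{|T|=j}\mathbb E|\det(RW)_{T,T}|^2=\sum_{|T|=j}\binom nj^{-1}\sum_{|T'|=j}|\det W_{T',T}|^2=1.$$
The last step is the Cauchy–Binet formula. Thus $\mathcal Z\le e^{\alpha n}$, except with probability $(n+1)e^{-\alpha n}$.

*The lower bound.* Suppose that $Y_0\in\mathcal A$ is an approximate eigenframe. Round its $\Lambda$ to a fixed grid of at most $C\varepsilon^{-2}$ matrices, so that $e=UY_0-Y_0\Lambda$ has norm at most $3\varepsilon$. By the symmetry $Z\mapsto-Z$ and the inequality $\cosh\ge1$,
$$\mathcal I_\Lambda\ge\int_{\|Z\|\le2\alpha}g(e+UZ-Z\Lambda)\,dZ\ge e^{-9\alpha^2n}\int_{\|Z\|\le2\alpha}g(UZ-Z\Lambda)\,dZ.$$

Use (4.9) with $V=U$ and $\rho=e^{-\alpha}$, so that $\eta\ge\alpha$. Under the normalized integrand of (4.9), the mean of $\|Z\|^2$ is at most $2n\sigma^2/\eta^2\le2\alpha^2$. At least half of that integral therefore comes from $\|Z\|\le2\alpha$. If $\mathcal Z\le e^{\alpha n}$, then
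$$\mathcal I_\Lambda\ge\tfrac12e^{-9\alpha^2n-2\alpha n}\mathcal Z^{-4}\ge e^{-7\alpha n}. \tag{4.10}$$

*The upper bound.* Put $K(Y,Y')=\mathbb E\,g(PY-Y')$. With an independent copy $P'$, this equals $\mathbb E\,g(PY-P'Y')$. Since the Gaussian kernel is positive semidefinite, so is $K$.

The function $K_0(Y)=K(Y,Y)$ is invariant under left multiplication by unitary monomial matrices and under right multiplication by $\Lambda$. Let $\mathcal B\supset\mathcal A^+$ be the ball of radius $2$. Two applications of Cauchy–Schwarz give
$$\mathbb E\mathcal I_\Lambda=\int_{\mathcal A^+}K(WY,Y\Lambda)\,dY\le\left(\int_{\mathcal B}K_0(WY)\,dY\right)^{1/2}\left(\int_{\mathcal A^+}K_0(Y)\,dY\right)^{1/2}.$$
The first integral equals $\int_{\mathcal B}K_0$. By invariance, the second equals $\int_{\mathcal B}K_0(Y)\,\mathbb P[PY\in\mathcal A^+]\,dY$. Hence
$$\mathbb E\mathcal I_\Lambda\le e^{-10\alpha n}\int_{\mathcal B}K_0 .$$

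Now use (4.9) with $V=P$, $\Lambda=I$ and $\rho=e^{-\varepsilon}$. Here $\eta^2\le2\varepsilon^2$, so
$$\int_{\mathcal B}K_0\le e^{8\alpha^2n}\,\mathbb E|\det(P-\rho)|^{-4}.$$
Each cycle of $R$ contributes a factor of modulus at least $1-\rho$ to the determinant. Let $q=\lceil(1-\rho)^{-4}\rceil$, which is at most $Cn^{3/5}$. The generating function for the number of cycles gives
$$\mathbb E\,q^{\#\text{cycles}}=\binom{n+q-1}{n}\le(n+1)^q.$$
Therefore $\int_{\mathcal B}K_0\le e^{\alpha n}$ and $\mathbb E\mathcal I_\Lambda\le e^{-9\alpha n}$.

By Markov's inequality, (4.10) has probability at most $e^{-2\alpha n}$ for each $\Lambda$. A union bound over the grid completes the proof. ∎

**Corollary 4.5 (Eigenframes are typical).** *Let $\Omega$ be the event that $Yt$ is $M^{-4}$-typical for every approximate eigenframe $Y$ and every $t\in\mathbb C^2$ with $\|t\|\le\log n$. Then $\mathbb P[\Omega]\ge1-e^{-\sqrt n}$.*

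*Proof.* Let $\mathcal A$ consist of those $Y$ with $\|Y\|^2\le2$ for which some such $Yt$ is not $M^{-4}$-typical. On the ball $\|v\|\le2\log n$, both sides of (4.5) and (4.6) are $C\log^3n$-Lipschitz.

Fix an $\alpha$-net of polynomial size for the admissible $t$. Since $\alpha=M^{-25}$, every $Y\in\mathcal A^+$ has a net point $t$ for which $Yt$ is not $M^{-9/2}$-typical.

If $\|Z\|>2$, then $PZ\notin\mathcal A^+$. Otherwise, apply Lemma 4.3 to each $Zt$ to get
$$\mathbb P[PZ\in\mathcal A^+]\le n^C\exp(-cn^{0.96})\le e^{-20\alpha n}.$$
Lemma 4.4 now applies. ∎

### 4.4. Most eigenvectors are flat

Call an index $a$ *regular* if $\Omega$ holds and
$$\sum_{x:\,nw_a(x)\ge2M}w_a(x)\le M^{-1/2}.$$

**Lemma 4.6 (Delocalization).** *The expected number of irregular indices is at most $CnM^{-1/2}\log n$.*

*Proof.* We first bound the number of large entries of an approximate eigenvector. We then apply the bound to random sums of eigenvectors.

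Assume $\Omega$. Let $v$ be a unit vector with $\|Uv-\lambda v\|\le\varepsilon$ for some $|\lambda|=1$, and put $v'=M^{-1/2}v$. Corollary 4.5, applied to $Y=(v,0)$, shows that $v'$ is $M^{-4}$-typical. Also $F(Wv')=F(Uv')\le F(v')+2\varepsilon$. So (4.6) gives
$$\frac1n\sum_x\phi(n|v_x|^2/M)\le\frac3{M^2},\qquad \phi(u)=\frac{1-e^{-\kappa^2u}}{\kappa^2}-(1-e^{-u}).$$
Since $\kappa<1$, the function $\phi$ is strictly increasing, and $\phi(0)=0$. Hence
$$\#\{x:n|v_x|^2\ge M\}\le Cn/M^2. \tag{4.11}$$

Partition the circle into arcs of lengths between $\varepsilon/2$ and $\varepsilon$. By Lemma 4.1 and Chebyshev's inequality, all of them satisfy $N_I\le\varepsilon n$, except with probability $C/(\varepsilon^2n)$. Assume that they do.

Fix an arc $I$ and a level $h\in[2M/n,\,2M\varepsilon]$. Let $\mathcal H$ be the set of pairs $(a,x)$ with
$$\theta_a\in I,\qquad w_a(x)\ge h,\qquad \mu_x(I)\le2M\varepsilon.$$
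Form a set $B$ by selecting each index with $\theta_a\in I$ independently, with probability $q=h/(8M\varepsilon)\le1/4$. Let $v=\sum_{a\in B}\pm u_a$ with independent random signs. If $B$ is nonempty, then $v/\sqrt{|B|}$ satisfies (4.11).

Fix $(a,x)\in\mathcal H$ and condition on $a\in B$.

- Another index $a'\in B$ has $w_{a'}(x)\ge h$ with probability at most $q\mu_x(I)/h\le1/4$.
- The mean of $|B|-1$ is at most $q\varepsilon n=hn/(8M)$. Since $hn/M\ge2$, we have $|B|>hn/M$ with probability at most $1/4$.
- For at least one of the two signs of $u_a$, we have $|v_x|^2\ge h$.

So, with unconditional probability at least $q/4$, the index $a$ is the only member of $B$ with $w_a(x)\ge h$, and $n|v_x|^2\ge M|B|$. For fixed $x$, these events are disjoint as $a$ varies. Taking expectations in (4.11) gives $q|\mathcal H|\le Cn/M^2$, that is,
$$h|\mathcal H|\le C\varepsilon n/M.$$

Sum over the arcs and over $O(\log n)$ dyadic levels. The pairs with $nw_a(x)\ge2M$ and $\mu_x(I)\le2M\varepsilon$ then carry total weight at most $Cn\log n/M$.

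The pairs with $\mu_x(I)>2M\varepsilon$ carry weight at most $\sum_{I,x}\mu_x(I)^2/(2M\varepsilon)$. By Lemma 4.2, this has mean at most $Cn/M$. The total weight is always $n$, so the events we excluded contribute at most $n/M$ in expectation. Thus
$$\mathbb E\sum_{a,x}w_a(x)\mathbf 1\{nw_a(x)\ge2M\}\le Cn\log n/M,$$
and the lemma follows from Markov's inequality. ∎

### 4.5. Flat eigenvectors are Gaussian

Let $\gamma(u)=2-4e^{-u}$, and define
$$A_{ab}=\sum_x\gamma(nw_a(x))\,w_b(x),\qquad B_{ab}=\sum_x nw_a(x)\,\gamma'(nw_a(x))\,w_b(x).$$
These quantities are always bounded by $2$ in modulus.

**Lemma 4.7 (Gaussian overlaps).** *If $a\neq b$ are regular, then $A_{ab}=O(M^{-1/10})$ and $B_{ab}=1+O(M^{-1/10})$. If $a$ is regular, then $A_{aa}=1+O(M^{-1/10})$.*

*Proof.* Let $Y=(u_a,u_b)$, so that $UY=Y\Lambda$ and $\|Yt\|=\|t\|$. Define
$$d(\rho)=\sup_{0<\|t\|\le\rho}\frac{|\Phi(Yt)-e^{-\|t\|^2/4}|}{\|t\|^2}.$$
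By regularity, $Yt=v_1+v_2$ with $\|v_1\|\le2\|t\|M^{-1/4}$ and $n\|v_2\|_\infty^2\le4M\|t\|^2$. The Taylor expansion of $J$ and (4.4) give $d(1/M)\le CM^{-1/4}$.

For $1/M\le\|t\|\le\log n$, we have $\Delta(Yt)\le2\|t\|M^{-1/4}$. Also $\Phi(WYt)=\Phi(UYt)=\Phi(Y\Lambda t)$. So (4.5) gives
$$|\Phi(Y\Lambda t)-\mathcal T(Yt)|\le C\|t\|^2M^{-1/4}.$$
The rows of $W$ are unit vectors, so $\prod_ye^{-|W_{xy}|^2\|t\|^2/4}=e^{-\|t\|^2/4}$. Comparing the two products factor by factor,
$$|\mathcal T(Yt)-e^{-\|t\|^2/4}|\le\|t\|^2\,d(\kappa\|t\|).$$
Since $\Lambda$ is unitary, $d(\rho)\le d(\kappa\rho)+CM^{-1/4}$ for $\rho\le\log n$. Iterating $O(\log n)$ times yields
$$|\Phi(Yt)-e^{-\|t\|^2/4}|\le M^{-1/5}\qquad(\|t\|\le\log n). \tag{4.12}$$

Write $\xi=nw_a(x)$ and $\zeta=nw_b(x)$, and let $\langle\cdot\rangle$ denote the average over $x$. Average (4.12) over the phase of $t_2$ and use (4.2). For $0\le r\le\frac12\log n$ and $0\le\tau\le1$,
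$$\langle J(r\sqrt\xi)J(\tau\sqrt\zeta)\rangle=e^{-(r^2+\tau^2)/4}+O(M^{-1/5}). \tag{4.13}$$

Take $\tau^2=M^{-1/10}$ and put $\tilde\zeta=4(1-J(\tau\sqrt\zeta))/\tau^2$, so that $0\le\tilde\zeta\le\zeta$. We have $\langle\zeta\rangle=1$. By (4.13) with $r=0$, it follows that $\langle|\zeta-\tilde\zeta|\rangle=O(M^{-1/10})$. Using (4.13) again,
$$\langle J(r\sqrt\xi)\,\zeta\rangle=e^{-r^2/4}+O(M^{-1/10}).$$

Integrate in $r$ as in (4.3). The range $r>\frac12\log n$ contributes less than any power of $1/n$. We obtain
$$\langle e^{-\xi}\zeta\rangle=\tfrac12+O(M^{-1/10}),\qquad \langle\xi e^{-\xi}\zeta\rangle=\tfrac14+O(M^{-1/10}),$$
which are the claims for $a\ne b$.

The proof of (4.12) also applies to $Y=(u_a,0)$ with $t_2=0$. It gives $\langle\xi e^{-\xi}\rangle=\frac14+O(M^{-1/10})$, which is the claim for $A_{aa}$. ∎

## 5. Proofs of our main theorems

### 5.1. Preliminaries

Let $\partial_x$ denote differentiation in the angle of $D_{xx}$, so that $\partial_xU=ie_xe_x^*U$. When the spectrum is simple, first-order perturbation theory gives
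$$\partial_x\theta_b=w_b(x),\qquad \partial_xw_a(x)=\sum_{b\ne a}w_a(x)w_b(x)\cot\frac{\theta_a-\theta_b}2. \tag{5.1}$$
For the second formula, use
$$\langle u_b,\partial_xu_a\rangle=\frac{i\,\overline{u_b(x)}\,u_a(x)}{1-e^{-i(\theta_a-\theta_b)}}\qquad(b\ne a).$$

We also need the following deterministic result.

**Lemma 5.1 (Kuijlaars and Miña-Díaz [16]).** *Let $(y_j)_{j\in\mathbb Z}$ be strictly increasing, with $y_{-1}<0\le y_0$. Suppose that $y_j/j\to1$ as $j\to\pm\infty$, and that $\lim_{S\to\infty}\sum_{0<|y_j|<S}1/y_j$ exists. Let $k(L)$ be the number of points in $[-L,L]$, and put*
$$\rho_L(x)=\lim_{S\to\infty}\prod_{L<|y_j|<S}(1-x/y_j)^2 .$$
*Consider the $k(L)$-point ensemble on $[-L,L]$ with density proportional to*
$$\prod_{i<j}(x_i-x_j)^2\prod_i\rho_L(x_i). \tag{5.2}$$
*As $L\to\infty$, its correlation kernel converges to $\sin\pi(x-y)/(\pi(x-y))$, uniformly on compact sets.*

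### 5.2. Proof of Theorem 2.1

Let $\mathcal R_n$ consist of those $R$ for which the expected number of irregular indices, given $R$, is at most $nM^{-1/4}$. By Lemma 4.6 and Markov's inequality, these make up a fraction at least $1-M^{-1/5}=1-n^{-1/2500}$ of all permutations.

Fix $R_n\in\mathcal R_n$. From now on, expectations are over $D$ only. Multiplying $D$ by a scalar phase preserves its law, the eigenvectors and the event $\Omega$. The points $p_a$ with irregular indices therefore have constant intensity, which is at most $M^{-1/4}$.

#### 5.2.1. Limit points

By Lemma 4.1, the processes $\Xi_n$ are tight, and their counts in a fixed interval have bounded moments of all orders. Let $\Xi$ be a subsequential limit. It is simple, has intensity one, and satisfies $\operatorname{Var}\Xi(I)\le|I|$ for every interval $I$. We must show that $\Xi$ is the sine process.

Chebyshev's inequality and Borel–Cantelli along $u=j^2$, together with monotonicity, show that $\Xi((0,u])/u\to1$ and $\Xi([-u,0))/u\to1$ almost surely.

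The difference $\mathcal D(u)=\Xi((0,u])-\Xi([-u,0))$ satisfies $\mathbb E|\mathcal D(u)|\le2\sqrt u$. Summation by parts then shows that $\sum1/p$ converges in principal value almost surely. So $\Xi$ satisfies the hypotheses of Lemma 5.1.

Put $c_n(u)=(2\pi/n)\cot(\pi u/n)$. For fixed $L$ and $S\ge2L$, we claim that
$$\mathbb E\sup_{|x|\le L}\Big|\sum_{|p_b|>S}c_n(x-p_b)\Big|\le C_LS^{-1/2}. \tag{5.3}$$
We have $|c_n(u)|\le C/|u|$ and $|c_n'(u)|\le C/u^2$ for $0<|u|\le3n/4$. Replacing $x$ by $0$ therefore costs $O(L/S)$ in expectation.

What remains is $-\int_S^{n/2}c_n\,d\mathcal D_n$, where $\mathcal D_n$ is defined like $\mathcal D$. Integrate by parts, using $c_n(n/2)=0$ and $\mathbb E|\mathcal D_n(u)|\le2\sqrt u$. This proves (5.3). The same argument bounds the tail of the principal-value sum $\sum_{p\in\Xi}2/(x-p)$.

#### 5.2.2. Integration by parts

Fix $L>0$ and $1\le i\le k$, and let $\Sigma_k=\{-L<x_1<\dots<x_k<L\}$. Take $\psi\in C_c^\infty(\Sigma_k)$. Take also $f\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ near $\pm L$.

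For a configuration with exactly $k$ points $x_1\le\dots\le x_k$ in $(-L,L)$, define
$$\Gamma=\psi(x_1,\dots,x_k)\prod_{|p|\ge L}(1-f(p)).$$
Let $\Gamma_i$ be the same expression with $\partial\psi/\partial x_i$ in place of $\psi$. On all other configurations, set $\Gamma=\Gamma_i=0$.

The function $\Gamma$ vanishes when a point is close to $\pm L$, or when two points of $(-L,L)$ are close to each other. It is thus smooth in the points. Its partial derivatives are bounded, and they vanish for points outside a fixed interval.

Let $a$ be the index with $p_a=x_i$. This eigenvalue is isolated on the support of $\Gamma$, so $\Gamma\,\gamma(nw_a(x))$ is a Lipschitz function of the angles of $D$. Its derivative $\partial_x$ therefore has mean zero. Sum over $x$, use (5.1), and divide by $n/2\pi$:
$$\mathbb E\Big[\sum_bA_{ab}\frac{\partial\Gamma}{\partial p_b}+\Gamma\sum_{b\ne a}B_{ab}\,c_n(p_a-p_b)\Big]=0. \tag{5.4}$$

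On the support of $\Gamma$, we have $|c_n(p_a-p_b)|\le C/(1+|p_b|)$ for $b\ne a$. Let $\mathcal E$ be the event that $[-L,L]$ contains a point with an irregular index, so that $\mathbb P[\mathcal E]\le2LM^{-1/4}$. By Lemma 4.7, replacing $A_{ab}$ by $\delta_{ab}$ and $B_{ab}$ by $1$ in (5.4) costs at most
$$C\,\mathbb E\sum_b\frac{M^{-1/10}+\mathbf 1\{b\text{ irregular}\}+\mathbf 1_{\mathcal E}}{1+|p_b|}.$$

The first two terms contribute $O(M^{-1/10}\log n)$, by the intensity bounds. For the third, Lemma 4.1 and Minkowski's inequality over unit intervals show that $\sum_b(1+|p_b|)^{-1}$ has $L^2$ norm $O(\log n)$. By Cauchy–Schwarz, this term contributes $O(M^{-1/8}\log n)$. Hence
$$\mathbb E\Big[\Gamma_i+\Gamma\sum_{b\ne a}c_n(x_i-p_b)\Big]\longrightarrow0 .$$

Truncate the sum at $|p_b|\le S$. We have $c_n(u)\to2/u$, and the truncated expression is uniformly integrable. Its limiting form is almost surely continuous at $\Xi$. Let $n\to\infty$ along the subsequence, and then let $S\to\infty$ using (5.3). We obtain, for $\Xi$,
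$$\mathbb E\Big[\Gamma_i+\Gamma\Big(\sum_{j\ne i}\frac2{x_i-x_j}+\mathrm{p.v.}\!\sum_{|p|>L}\frac2{x_i-p}\Big)\Big]=0. \tag{5.5}$$

#### 5.2.3. Identification of the limit

Almost surely, $\Xi$ has no point at $\pm L$. Shrink the neighborhoods of $\pm L$ on which $f=1$. By dominated convergence, (5.5) extends to every $f\in C_c^\infty(\{|p|>L\};[0,1])$.

The products $\prod(1-f(p))$ form a multiplicative class that generates the $\sigma$-field of the configuration outside $[-L,L]$. So (5.5), with the product removed, holds conditionally on that configuration. Using a countable $C^1$-dense family of $\psi$, it holds almost surely for all $\psi$ at once.

Let $\nu$ be the conditional law of the inside points, restricted to the event that there are $k$ of them. It lives on $\Sigma_k$ because $\Xi$ is simple. Let $w$ be the weight (5.2) built from the outside points. It is smooth and positive on $\Sigma_k$, and the inner parenthesis in (5.5) equals $\partial_i\log w$. Therefore
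$$\int\partial_i(\psi w)\,w^{-1}\,d\nu=0\qquad\text{for all }i\text{ and }\psi .$$
The measure $w^{-1}\nu$ thus has zero distributional gradient on the connected set $\Sigma_k$. It is a constant multiple of Lebesgue measure.

We have shown that, given the outside configuration and the number of inside points, the inside points have density proportional to (5.2). Let $K_L$ be the corresponding correlation kernel. For any $f\in C_c(\mathbb R;[0,1])$ and all large integers $L$,
$$\mathbb E\prod_{p\in\Xi}(1-f(p))=\mathbb E\det(I-fK_L).$$
The Fredholm determinants lie in $[0,1]$. By Lemma 5.1, they converge almost surely to the corresponding determinant for the sine kernel. Bounded convergence shows that $\Xi$ is the sine process.

Every subsequential limit is the same, so $\Xi_n$ converges. The moment bounds of Lemma 4.1 give (2.1).

The convergence holds along every sequence $R_n\in\mathcal R_n$, so it is uniform over $\mathcal R_n$. Lemma 4.1 also holds for the remaining permutations, whose proportion tends to zero. This gives the statement for random $R_n$. ∎

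### 5.3. Proof of Theorem 3.1

The matrix $W=\bigoplus_v\sigma_v$ satisfies the hypothesis of Theorem 2.1. Retain the wirings in $\mathcal R_n$.

For rationally independent lengths, the flow $s\mapsto(e^{is\ell_x})_x$ is equidistributed on the torus, by Weyl's theorem. For large $n$, the support of $f$ lies in $(-n/2,n/2)^k$, so the sum in the theorem is a continuous function of the phases. The limit in $T$ is therefore the left side of (2.1), and Theorem 2.1 completes the proof. ∎
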